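\documentclass[a4paper,11pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\de}{\,\mathrm{d}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\Bex}{B_{\mathrm{ex}}}

\begin{document}

\title{Meissner Effect of the Charged Bose Gas at Positive Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study bosons with Coulomb repulsion in a neutralizing background, coupled to a self-generated classical magnetic field. The density is large but fixed, and the temperature may be much larger than the plasma energy. We prove that this gas expels weak applied magnetic fields in the thermodynamic limit. Below a threshold that does not depend on the volume, a constant applied field produces an induction whose square integral is at most of surface order. This follows from a lower bound for the free energy that is linear in the magnetic flux. The proof uses the c-number substitution in the form of Deuchert and Seiringer, which acts on a given state. We apply it adaptively, one mode at a time, along the vortex lines that it reveals.
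\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and main results}

\subsection{Background and summary}

The Meissner effect is the expulsion of weak magnetic fields from the bulk of a superconductor. In 1955 Schafroth \cite{Sch} proposed the charged Bose gas as a microscopic model for it. He neglected the Coulomb forces and found that the free energy of the condensed ideal gas in a uniform field $B$ contains a term proportional to $|B|$. The Coulomb forces are essential, however. Without them the condensate can contract into a small field-free region and let the flux pass everywhere else. They were included on the level of Bogoliubov theory by Foldy \cite{Fo} and Fetter \cite{Fe}. Friedberg, Lee and Ren \cite{FLR} argued that they change Schafroth's critical field and lead to a superconductor of type II.

Rigorous results on the interacting gas mostly concern its energy. Foldy's formula for the ground state energy at high density was proved in \cite{LS,So}, and the exchange correction to the free energy above the critical temperature in \cite{Sei}. Concerning the Meissner effect, Sewell \cite{Sew} related it to off-diagonal long range order, which is an assumption in his work. Bru and de Siqueira Pedra \cite{BP} established it for a lattice model with a mean-field pairing interaction. It is well understood in Ginzburg--Landau theory \cite{SS}, which has been derived from the BCS functional for weak external fields \cite{FHSS}. For classical lattice Higgs models there are proofs of a mass gap and of symmetry breaking \cite{BBIJ,KK}. Recently, Bose--Einstein condensation at positive temperature has been announced for the neutral hard-sphere gas \cite{OAI}. We are not aware of a proof of the Meissner effect for the charged Bose gas with its Coulomb interaction, at any temperature.

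An asymptotic formula for the free energy per unit volume cannot give such a proof. Its error term is proportional to the volume, and it hides the cost of the flux as soon as $B$ is small. One needs an estimate whose error is proportional to the length of the vortex lines.

In this paper we prove such an estimate and deduce the Meissner effect in the thermodynamic limit. Our starting point is an idea of Deuchert and Seiringer \cite{DS}, developed for the neutral gas in the Gross--Pitaevskii limit. They combine the c-number substitution \cite{LSY} with the Gibbs variational principle in such a way that it turns a given state into a random state. The procedure can therefore be repeated, and the next mode can be chosen in the light of the c-numbers found so far. We use this freedom to substitute only the modes along the long vortex lines.

\subsection{Notation}

The letters $c,C$ denote positive numerical constants, and a subscript indicates dependence on a parameter. We write $t_\pm=\max\{\pm t,0\}$. The ball of radius $r$ about $x$ is $\cB_r(x)$, and
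\[
Q_x=x+[-\tfrac12,\tfrac12]^3,\qquad Q_x^*=x+[-3,3]^3 .
\]
Traces over the Fock space and over the one-particle space are denoted by $\Tr$ and $\tr$. The entropy of a state is $S(\Gamma)=-\Tr\Gamma\ln\Gamma$.

\subsection{The model}

Let $L\in\mathbb N$ and $\Lambda=(\mathbb R/L\mathbb Z)^3$. The pair potential $v$ is the integral kernel of $P^{-1}$, where
\begin{equation}
P=-\Delta+\mu^2,\qquad L^{-3/2}\le\mu\le1 .
\end{equation}
The mass $\mu$ is the customary regularization of the zero Fourier mode, and all our bounds are uniform in it. The case of interest is $\mu=L^{-3/2}$. Then $v(x)-1\to(4\pi|x|)^{-1}$ as $L\to\infty$, so the interaction is the unscreened Coulomb repulsion.

We allow all vector potentials of the form
\[
A(x)=A_{\mathrm{per}}(x)+\tfrac12\bar B\times x,\qquad \bar B\in2\pi L^{-2}\mathbb Z^3,
\]
with $A_{\mathrm{per}}$ smooth and periodic. The induction $B=\operatorname{curl}A$ is periodic with mean $\bar B$. One-particle functions obey the magnetic periodic boundary conditions $\psi(x+Le_k)=e^{-\frac i2L(\bar B\times e_k)\cdot x}\psi(x)$, and $D=-i\nabla+A$. For a background density $\varrho>0$, the Hamiltonian on the bosonic Fock space is
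\begin{equation}\label{eq:H}
H(A)=\sum_jD_j^2+\frac1\varrho\sum_{i<j}v(x_i-x_j)-\sum_j\int_\Lambda v(x_j-y)\de y+\frac\varrho2\iint_{\Lambda^2}v(x-y)\de x\de y .
\end{equation}
Its free energy at temperature $T=1/\beta>0$ is $F(A)=-T\ln\Tr e^{-\beta H(A)}$.

In terms of the mass $M$, the charge $e$ and the number density $n$ of the particles, our unit of length is $\xi=(\hbar^2/8\pi Me^2n)^{1/4}$. Our unit of energy is $\hbar\omega_{\mathrm p}/\sqrt2$, with $\omega_{\mathrm p}$ the plasma frequency. The number $\varrho=n\xi^3$ is proportional to $(na_0^3)^{1/4}$, where $a_0$ is the Bohr radius. Thus large $\varrho$ means high density. The small parameter in what follows is
\begin{equation}
\vartheta=\frac{(1+T)^{5/2}}\varrho+\frac1L .
\end{equation}

In an applied field $\Bex\in L^\infty(\Lambda;\mathbb R^3)$, the induction is determined by minimizing the Gibbs potential
\begin{equation}
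\mathcal G(A)=F(A)+\kappa^2\varrho\int_\Lambda|B-\Bex|^2
\end{equation}
over $A$. Here $\kappa$ is the ratio of the London penetration depth to $\xi$. It is large for a non-relativistic gas.

\subsection{The main theorems}

For an integer $1\le\ell\le L$, divide each coordinate circle into intervals with integer endpoints and lengths in $[\ell,2\ell]$. Let $\mathcal P_\ell$ be the resulting partition of $\Lambda$ into boxes.

\begin{theorem}[Cost of magnetic flux]\label{thm:flux}
There are $c_*,\delta_*>0$ with the following property. For each $\delta\in(0,\delta_*]$ there is $\vartheta(\delta)>0$ such that, if $\vartheta\le\vartheta(\delta)$, then
\begin{equation}\label{eq:main}
F(A)\ge F(0)+\delta\varrho\left(c_*\sum_{\Omega\in\mathcal P_\ell}\Big|\int_\Omega B\Big|-\int_\Lambda|B|^2-\frac{L^3}\ell\right)
\end{equation}
for all $A$, $\mu$ and $\ell$.
\end{theorem}

\begin{theorem}[Meissner effect]\label{thm:meissner}
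Let $\kappa>0$, $\delta=\min\{\delta_*,\kappa^2/4\}$ and $B_*=c_*\delta/(2\kappa^2)$. Assume that $\vartheta\le\vartheta(\delta)$ and $\|\Bex\|_\infty\le B_*$. Let $\Bex^\ell$ be the function that equals the average of $\Bex$ on each box of $\mathcal P_\ell$. Then, for all $A$ and $\ell$,
\begin{equation}\label{eq:meissner}
\mathcal G(A)\ge\mathcal G(0)+\kappa^2\varrho\left(\frac12\int_\Lambda|B|^2-\frac{L^3}\ell-4\int_\Lambda|\Bex-\Bex^\ell|^2\right).
\end{equation}
This has the following consequences.
\begin{enumerate}
\item[(a)] If $\Bex$ is constant, then $\inf\mathcal G\ge\mathcal G(0)-\kappa^2\varrho L^2$, and every $A$ with $\mathcal G(A)\le\mathcal G(0)$ satisfies $\int_\Lambda|B|^2\le2L^2$.
\item[(b)] Let $\Bex(x)=B_0(x/L)$ for a fixed measurable $B_0$, and let $L\to\infty$ at fixed $\varrho$, $T$ and $\kappa$. Then every sequence with $\mathcal G(A)\le\inf\mathcal G+o(L^3)$ satisfies $L^{-3}\int_\Lambda|B|^2\to0$.
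\end{enumerate}
\end{theorem}

The density is not sent to infinity in these statements. At fixed values of all parameters, the bulk induction vanishes exactly on a whole interval of applied fields.

\subsubsection*{Remarks:}
\begin{enumerate}
\item For a uniform field, \eqref{eq:main} with $\ell=L$ reads
\[
L^{-3}(F(A)-F(0))\ge\delta\varrho\,(c_*|B|-|B|^2-L^{-1}).
\]
So the cusp of the free energy at $B=0$ found by Schafroth survives the Coulomb interaction.
\item For $\kappa\ge1$ the threshold $B_*$ is of order $\kappa^{-2}$. Ginzburg--Landau theory predicts a lower critical field of order $\kappa^{-2}\ln\kappa$ for large $\kappa$. We make no attempt to find its sharp value.
\item We cover the temperatures $0<T\le c\varrho^{2/5}$. Since the constants do not depend on $T$, the theorems also hold for the ground state energy. The critical temperature of the ideal gas is of order $\varrho^{2/3}$, and our proof does not reach it.
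\item We work in the grand canonical ensemble. By Proposition~\ref{prop:apriori} below, the Gibbs state at $A=0$ satisfies $\langle|N-\varrho L^3|\rangle\le C\varrho\mu^2L^3$. For $\mu=L^{-3/2}$ the net charge therefore stays bounded as $L\to\infty$.
\item The magnetic field is classical and is fixed by minimization, as in \cite{Sch,FLR}. Its thermal and quantum fluctuations are not part of the model. The particles are treated without approximation.
\item We neither assume nor prove Bose--Einstein condensation.
\end{enumerate}

\subsection{The proof strategy}

Section~\ref{sec:local} concerns the gas at $A=0$, with a mass and a background that vary in space. We compare its Gibbs state with states in which particles have been removed or added. This gives local bounds that are uniform in the volume.

In Section~\ref{sec:stability} we combine these bounds with the diamagnetic inequality. The result concerns an arbitrary state in an arbitrary magnetic field and a large connected set $M$. It says that kinetic energy and missing density near $M$ raise the free energy above the exact value $F(0)$, up to an error that is a small multiple of $\varrho|M|$.

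In Section~\ref{sec:proof} we attach one mode to each unit cube. We replace the modes on the walls of the boxes of $\mathcal P_\ell$ by c-numbers. The phases of these numbers define a vorticity, and we continue the substitution along every vortex line that we meet. Each step costs $o(\varrho)$, while each unit of vortex length contributes an amount of order $\varrho$. Flux quantization bounds the total length from below.

Besides \cite{DS}, we borrow several ideas. A maximum principle for correlation functions was used for the classical Coulomb gas by Thoma \cite{Th}. The cycle expansion goes back to Feynman and Ginibre \cite{Gi}. Logarithmic cutoffs are familiar from the Mermin--Wagner theorem, and adaptive exploration from percolation theory, see e.g.\ \cite{DRT}.

Throughout the proofs $\vartheta$ is small, and $o(1)$ stands for a quantity bounded by a function of $\vartheta$ that vanishes as $\vartheta\to0$.

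\section{Local bounds without magnetic field}\label{sec:local}

\subsection{The comparison Hamiltonians}

Let $m$ and $b$ be smooth functions on $\Lambda$ with $\frac12\le m\le1$ and $\frac12\le b\le2$. We define
\begin{equation}
H_{m,b}(A)=\sum_jD_j\cdot m(x_j)D_j+\frac1\varrho\sum_{i<j}v(x_i-x_j)-\sum_jv*b(x_j)+\frac\varrho2\int b\,(v*b),
\end{equation}
so that $H(A)=H_{1,1}(A)$. Let $F_{m,b}$ be the free energy of $H_{m,b}(0)$. By the diamagnetic inequality for bosons \cite{Si}, the kernel of $e^{-\beta H_{m,b}(A)}$ is bounded in absolute value by that of $e^{-\beta H_{m,b}(0)}$. Together with the Gibbs variational principle this gives
\begin{equation}\label{eq:dia}
\Tr H_{m,b}(A)\Gamma-TS(\Gamma)\ge F_{m,b}
\end{equation}
for every $A$ and every state $\Gamma$ on the Fock space.

In the rest of this section $A=0$, and $\langle\cdot\rangle$ is the expectation in the Gibbs state $\Gamma$ of $H=H_{m,b}(0)$. No constant depends on $m$ or $b$. Since $\inf v>0$, the particle number has Gaussian tails, and all expectations below are finite. We put $h=-\nabla\cdot m\nabla$ and
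\begin{equation}
\nu=\sum_j\delta_{x_j},\qquad\Phi=v*(\nu/\varrho-b),\qquad\bar\Phi=\langle\Phi\rangle .
\end{equation}
We write $\nu(u)=\sum_ju(x_j)$. By $\Phi_j$ we denote the potential at $x_j$ of the configuration without $x_j$.

Fix a radial probability density $\eta$ supported in $\cB_1(0)$, with $\sqrt\eta$ smooth. The smeared potential and the smeared density are
\[
\phi=\eta*\Phi,\qquad n=\eta*\nu/\varrho .
\]
They satisfy $P\phi=n-\eta*b$. For a function $G$ of the configuration we write $|\nabla G|^2=\sum_j|\nabla_{x_j}G|^2$.

\begin{lemma}\label{lem:pointwise}
For every configuration and every $x\in\Lambda$ we have $\Phi_-\le\phi_-+C$ and
\begin{equation}\label{eq:harnack}
\Phi(y)\ge c\,\phi_+(x)-C\int_{\cB_5(x)}\phi_--C\qquad\text{for }|y-x|\le2 .
\end{equation}
Moreover, there is a probability measure $\pi_x$, independent of the configuration, such that $\Xi(x)=\int|\phi|\de\pi_x$ satisfies
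\begin{equation}\label{eq:Xi}
\varrho^{-1}\nu(\cB_2(x))+\varrho\sum_j|\nabla_{x_j}\phi(x)|^2\le C(1+\Xi(x)).
\end{equation}
\end{lemma}

\begin{proof}
Let $k$ be a radial probability density supported in $\cB_3(0)$. By Lemma~\ref{lem:v}(c) in the Appendix,
\[
\Phi\ge c_k\,k*\Phi-C\qquad\text{with }c\le c_k\le1 .
\]
The choice $k=\eta$ gives the first claim. If $k$ is uniform on $\cB_3(0)$, then $k(y-\cdot)\ge c\,\eta(x-\cdot)$ for $|y-x|\le2$. Since $\eta*\Phi_+\ge\phi_+$, this gives \eqref{eq:harnack}.

Next, test $\nu/\varrho=b+P\Phi$ against a bump function that equals one on $\cB_2(x)$ and is supported in $\cB_3(x)$. Using $\eta*|\Phi|=\phi+2\eta*\Phi_-$, we find
\[
\varrho^{-1}\nu(\cB_2(x))\le C+C\int_{\cB_3(x)}|\Phi|\le C+C\int_{\cB_5(x)}|\phi| .
\]
Finally, $\sum_j|\nabla_{x_j}\phi(x)|^2=\varrho^{-2}\sum_j|\nabla v*\eta|^2(x-x_j)$. We group the particles into unit cubes and use Lemma~\ref{lem:v}(b) and the last bound. This proves \eqref{eq:Xi}.
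\end{proof}

\subsection{Removing and adding particles}

\begin{lemma}\label{lem:removal}
Let $\omega$ and $g$ be smooth real functions on $\Lambda$ with $\|g\|_\infty\le1$. Let $G$ be a positive multiple of $e^{\nu(g)}$, and let $G_j$ be its value on the configuration without $x_j$. Let $\tilde\gamma$ be the operator with kernel $\omega(y)\omega(y')\langle a_{y'}^*G^2a_y\rangle$. Then, with $\omega_j=\omega(x_j)$,
\begin{multline}\label{eq:removal}
\tfrac14\tr[-\Delta\tilde\gamma]+\Big\langle\sum_j\omega_j^2G_j^2\Phi_j\Big\rangle\\
\le\Big\langle\sum_j\Big(|\nabla\omega(x_j)|^2G_j^2+\omega_j^2|\nabla G_j|^2+CT\|g\|_\infty\omega_j^2G_j^2\Big)\Big\rangle+C\vartheta\varrho\,\langle G^2\rangle\int\omega^2 .
\end{multline}
\end{lemma}

\begin{proof}
We use the energy--entropy balance inequality \cite[Theorem~5.3.15]{BR},
\[
\langle X^*[H,X]\rangle\ge T\langle X^*X\rangle\ln\frac{\langle X^*X\rangle}{\langle XX^*\rangle}.
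\]
In a Gibbs state it is Jensen's inequality in an eigenbasis of $H$. We take $X_k=G\,a(\omega e_k)$, where $e_k$ are the normalized plane waves, and sum over $k$.

On the $N$-particle sector, $H_N=h_y+\Phi(y)+H_{N-1}$, where $y$ is the coordinate of one particle and $\Phi$ is generated by the others. For an eigenfunction $\Psi$ with eigenvalue $E$ and a real multiplier $u$, we have
\[
\langle u\Psi,(H_N-E)u\Psi\rangle\le\int|\nabla u|^2|\Psi|^2 .
\]
We apply this with $u=\omega(y)G$, where $G$ depends on the other $N-1$ particles. It follows that
\[
\sum_k\langle X_k^*[H,X_k]\rangle\le\Big\langle\sum_j\big(|\nabla\omega(x_j)|^2G_j^2+\omega_j^2|\nabla G_j|^2-\omega_j^2G_j^2\Phi_j\big)\Big\rangle-\tr[h\tilde\gamma].
\]

Put $n_k=\langle X_k^*X_k\rangle=\langle e_k,\tilde\gamma e_k\rangle$. Since $a(u)G=G\,a(e^gu)$, we have $\langle X_kX_k^*\rangle=n_k'+s$, where
\[
n_k'=\langle e_k,e^g\tilde\gamma e^ge_k\rangle,\qquad s=\langle G^2\rangle L^{-3}\int\omega^2 .
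\]
For $u,t>0$ one has $u\ln(1+1/u)\le tu+\sqrt2\,e^{-t/2}$. Indeed, either $\ln(1+1/u)\le t$, or $u<(e^t-1)^{-1}$ and we use $u\ln(1+1/u)\le\min\{1,\sqrt u\}$. With $t=k^2/(4T)$ we obtain
\[
Tn_k\ln\frac{n_k'+s}{n_k}\le\tfrac14k^2n_k+\sqrt2\,Ts\,e^{-k^2/8T}+T|n_k'-n_k| .
\]
Now $\sum_k|n_k'-n_k|\le\|e^g\tilde\gamma e^g-\tilde\gamma\|_1\le C\|g\|_\infty\tr\tilde\gamma$. Also
\[
TL^{-3}\sum_ke^{-k^2/8T}\le C(1+T)^{5/2}\le C\vartheta\varrho .
\]
Since $h\ge-\frac12\Delta$, the claim follows.
\end{proof}

\begin{lemma}\label{lem:adding}
Let $K\ge1$. If $\vartheta$ is small enough, depending on $K$, then $\langle e^{-K\phi(x)}\rangle\le C_K\langle e^{\Xi(x)/2}\rangle$ for all $x$.
\end{lemma}

\begin{proof}
Write $\mathcal F(\Gamma')=\Tr H\Gamma'-TS(\Gamma')$. Take any state $\Gamma'$, with expectation $\langle\cdot\rangle'$. We apply to it the Weyl displacement by the function
\[
\sqrt{\varrho\,\eta(y-x)}\;e^{i\theta+ik\cdot(y-x)} .
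\]
This leaves the entropy unchanged. We average the energy over a uniform phase $\theta$ and over a centered Gaussian $k$ of variance $2/\epsilon$, where $0<\epsilon<1$.

The direct interaction with the gas and the background is $\varrho\langle\phi(x)\rangle'$. The kinetic energy and the self-interaction of the added particles are at most $C\varrho/\epsilon$. The exchange term is a one-body operator with kernel
\[
\sqrt{\eta(y-x)}\;v(y-y')\,e^{-|y-y'|^2/\epsilon}\sqrt{\eta(y'-x)} ,
\]
which is bounded by $C\epsilon\,\eta(\cdot-x)$. Hence
\begin{equation}\label{eq:displace}
F_{m,b}\le\mathcal F(\Gamma')+\varrho\,\big\langle\phi(x)+C/\epsilon+C\epsilon\,n(x)\big\rangle'.
\end{equation}

We choose $\Gamma'=G\Gamma G$, where $G^2=e^{-K\phi(x)}/\langle e^{-K\phi(x)}\rangle$. The state $\Gamma''=\Gamma^{1/2}G^2\Gamma^{1/2}$ has the same spectrum as $\Gamma'$, and $\Tr H\Gamma'\le\Tr H\Gamma''+\langle|\nabla G|^2\rangle$.

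The difference $\mathcal F(\Gamma'')-F_{m,b}$ is $T$ times the relative entropy of $\Gamma''$ with respect to $\Gamma$. The map $u\mapsto\Gamma^{1/2}u\Gamma^{1/2}$ is a channel from densities on configuration space to states. By monotonicity, this relative entropy is at most $\langle G^2\ln G^2\rangle$. Therefore
\[
\mathcal F(\Gamma')\le F_{m,b}+\langle|\nabla G|^2\rangle+T\langle G^2\ln G^2\rangle .
\]
We insert this into \eqref{eq:displace} and multiply by $\langle e^{-K\phi}\rangle/\varrho$. With \eqref{eq:Xi}, $-u\ln u\le1$ and $KT\le\varrho/2$, we obtain
\[
\big\langle e^{-K\phi}(-\phi-Y)\big\rangle\le C,\qquad Y=C/\epsilon+C(\epsilon+K^2\varrho^{-2})(1+\Xi),
\]
where all functions are evaluated at $x$. Since $e^{Kt}\le e^{Kt}(t-Y)+e^{K(Y+1)}$ for all real $t$, it follows that $\langle e^{-K\phi}\rangle\le C+\langle e^{K(Y+1)}\rangle$. We conclude by choosing $\epsilon=c/K$.
\end{proof}

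\subsection{A bound on the potential}

\begin{proposition}\label{prop:apriori}
For all $x\in\Lambda$ we have $\langle e^{|\phi(x)|}\rangle\le C$. Consequently,
\begin{equation}\label{eq:apriori}
\langle\nu(Q_x)^2\rangle\le C\varrho^2,\qquad\int_{Q_x}\langle\Phi^2\rangle\le C,\qquad\bar\Phi\ge-C .
\end{equation}
\end{proposition}

\begin{proof}
Let $\Theta$ be the positive convex function with $\Theta(-\infty)=0$ and $\Theta'(t)=e^t\ln(1+e^t)$. It satisfies $\Theta\le\Theta'$ and $t_+e^t\le\Theta'\le t_+e^t+1$. For a constant $K\ge2$ to be fixed below, put
\[
\mathcal M=1+\sup_x\langle\Theta(\phi(x))\rangle+\sup_x\langle e^{-K\phi(x)}\rangle<\infty .
\]
Then $\langle(1+|\phi(x)|)e^{|\phi(x)|}\rangle\le C\mathcal M$ for all $x$, with $C$ independent of $K$. By Jensen's inequality, $\langle e^{\Xi(x)}\rangle\le C\mathcal M$. Lemma~\ref{lem:adding} therefore bounds the second supremum by $C_K\mathcal M^{1/2}$.

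Let $x$ be a point where the first supremum is attained. The Laplacian of $\langle\Theta(\phi)\rangle$ is nonpositive there. By convexity,
\[
0\ge\big\langle\Theta'(\phi)(\mu^2\phi+\eta*b-n)\big\rangle\ge\tfrac12\langle\Theta'(\phi)\rangle-C-\langle n\,\Theta'(\phi)\rangle .
\]
Here and below the functions are evaluated at $x$. Since $\langle n\rangle\le C\mathcal M^{1/2}$ by \eqref{eq:Xi}, we get
\begin{equation}\label{eq:maxpr}
\langle\Theta(\phi)\rangle\le2\langle n\phi_+e^\phi\rangle+C\mathcal M^{1/2}.
\end{equation}

We apply Lemma~\ref{lem:removal} with $G^2=e^{\phi(x)}$, so that $0\le g\le C/\varrho$. For $\omega$ we take the square of a bump function that equals one on $\cB_1(x)$ and is supported in $\cB_2(x)$. For any $0<\epsilon<1$ it satisfies
\[
|\nabla\omega|^2\le C\omega\le\epsilon1_{\cB_2(x)}+C\omega^2/\epsilon .
\]
Put $n'=\nu(\omega^2)/\varrho$, so that $n\le Cn'$. Removing one particle changes $\phi$ by at most $C/\varrho$. We can thus bound $\Phi_j$ from below by \eqref{eq:harnack} and use \eqref{eq:Xi} for the gradient terms. This yields
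\[
\big\langle n'e^\phi(\phi_+-Y)\big\rangle\le C\big\langle e^\phi(1+\epsilon\Xi)\big\rangle,\qquad
Y=\frac C\epsilon+\frac{C_1}{|\cB_5|}\int_{\cB_5(x)}\phi_-+\frac C\varrho\,\Xi ,
\]
where $C_1$ is a numerical constant.

We have $e^t\le\epsilon|t|e^{|t|}+C_\epsilon$ and $|s|e^t\le|s|e^{|s|}+|t|e^{|t|}$. So the right side is at most $C\epsilon\mathcal M+C_\epsilon$. Furthermore,
\[
\tfrac12\phi_+e^\phi\le e^\phi(\phi_+-Y)+e^{3Y}.
\]
We now fix $K=\max\{2,12C_1\}$. For large $\varrho$, \eqref{eq:Xi} and the inequalities of H\"older and Jensen give
\[
\langle n'e^{3Y}\rangle\le C_\epsilon\langle e^\Xi\rangle^{1/4}\sup_y\langle e^{K\phi_-(y)}\rangle^{1/4}\le C_\epsilon\mathcal M^{1/2}.
\]
With \eqref{eq:maxpr} we arrive at $\mathcal M\le C\epsilon\mathcal M+C_\epsilon\mathcal M^{1/2}$. Choosing $\epsilon$ small proves $\mathcal M\le C$.

The first and the third bound in \eqref{eq:apriori} now follow from Lemma~\ref{lem:pointwise}. For the second, Lemma~\ref{lem:v}(c) gives
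\[
|\Phi-c_\eta\phi|\le C+\varrho^{-1}(v1_{\cB_1(0)})*\nu ,
\]
and $v1_{\cB_1(0)}$ is bounded in $L^2$.
\end{proof}

The derivative of $F_{m,b}$ in the direction $\dot b$ is $-\varrho\int\dot b\,\bar\Phi$. Hence \eqref{eq:apriori} implies
\begin{equation}\label{eq:lipschitz}
|F_{m,b}-F_{m,b'}|\le C\varrho\sum_x\|b-b'\|_{L^2(Q_x)} .
\end{equation}
Here and below, $\sum_x$ without further specification runs over $\mathbb Z_L^3=(\mathbb Z/L\mathbb Z)^3$.

\subsection{Adding a long cycle}

The next bound is where we use the positivity of the heat kernel at $A=0$.

\begin{lemma}\label{lem:cycle}
As an operator on $L^2(\Lambda)$, $h+\bar\Phi\ge-o(1)$.
\end{lemma}

\begin{proof}
Let $\cB$ be a ball of radius $r=\min\{L/4,\varrho^{1/60}\}$, and let $\lambda$ be the lowest Dirichlet eigenvalue of $h+\bar\Phi$ in $\cB$. By IMS localization, whose error is $C/r^2$, it suffices to show $\lambda\ge-o(1)$. We may assume $\lambda<0$.

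Let $k_t$ be the Dirichlet heat kernel of $h+\bar\Phi$ in $\cB$. Since $\bar\Phi\ge-C$, Aronson's bound \cite{Ar} gives
\[
k_t(y,y')\le Ct^{-3/2}e^{-c|y-y'|^2/t}\qquad\text{for }t\le1 .
\]
By the semigroup property, $k_t\le Ce^{-\lambda t}$ for $t\ge1$.

Put $s=\lceil\varrho^{1/5}T\rceil$ and $\tau=s\beta\ge\varrho^{1/5}$. We use the Feynman--Kac representation of the Bose gas \cite{Gi}, with the diffusion generated by $-h$. In the $N$-particle sector, the numerator of $\langle\nu(\cB)\rangle$ is $1/(N-1)!$ times a sum over permutations of nonnegative terms, in which particle $1$ starts in $\cB$. We keep only the permutations in which this particle lies on a cycle of length $s$. There are $(N-1)!/(N-s)!$ such cycles, and the remaining particles reproduce the partition function. Therefore
\[
\langle\nu(\cB)\rangle\ge\mathbb E\int_\cB\!\de y\int\!\de W_{y,y}^\tau(\gamma)\,\exp\Big(-\int_0^\tau\Phi_t(\gamma_t)\de t-\frac1\varrho\sum_{0\le i<j<s}\int_0^\beta v(\gamma_{t+i\beta}-\gamma_{t+j\beta})\de t\Big).
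\]
Here $W^\tau_{y,y}$ is the unnormalized bridge measure, and $\mathbb E$ is the path expectation of the gas. The function $\Phi_t$ is the potential of the gas at time $t$ modulo $\beta$, so $\mathbb E\Phi_t=\bar\Phi$.

We apply Jensen's inequality to $\mathbb E$ and restrict to loops that stay in $\cB$. Then we apply it again, to the normalized loop measure with weight $e^{-\int\bar\Phi(\gamma_t)\de t}$. The result is
\[
\langle\nu(\cB)\rangle\ge\tr k_\tau\,\exp\Big(-\frac\beta\varrho\sum_{0\le i<j<s}w((j-i)\beta)\Big),\qquad
w(t)=\frac{\iint k_t\,k_{\tau-t}\,v(y-y')\de y\de y'}{\tr k_\tau}.
\]
Note that $w(t)=w(\tau-t)$ and $\tr k_\tau\ge e^{-\lambda\tau}$. For $\beta\le t\le\tau/2$, the kernel bounds give $w(t)\le Cr^6(1+T)^{1/2}$. By \eqref{eq:apriori}, $\langle\nu(\cB)\rangle\le C\varrho r^3$. Since $s-1\le\varrho^{1/5}T$ and $1+T\le\varrho^{2/5}$, we conclude that
\[
-\lambda\le\frac{\ln(C\varrho r^3)}\tau+\frac{C(s-1)r^6(1+T)^{1/2}}\varrho\le C\varrho^{-1/10}.\qedhere
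\]
\end{proof}

\subsection{The local energy}

Put $a=\varrho^{-1/3}$ and split $v=v_a+y_a$, where $y_a$ is the kernel of $(P+a^{-2})^{-1}$. Define
\[
\Phi^a=v_a*(\nu/\varrho-b)=a^{-2}y_a*\Phi,\qquad\bar\Phi^a=\langle\Phi^a\rangle .
\]
Then $\nu/\varrho-b=P(1+a^2P)\Phi^a$. Since $y_a\ge0$ and $\int y_a\le a^2$, the second bound in \eqref{eq:apriori} also holds for $\Phi^a$. For a weight $\omega$ we write
\[
\mathcal D(\omega)=\sum_x\sup_{Q_x}|\nabla\omega|^2 .
\]

\begin{lemma}\label{lem:energy}
Let $\omega>0$ be smooth with $|\nabla\omega|+|\Delta\omega|\le C\omega$. Let $\gamma$ be the one-particle density matrix of $\Gamma$. Then
\begin{equation}
\frac1\varrho\tr[-\nabla\cdot\omega^2\nabla\gamma]+\int\omega^2\big(|\nabla\bar\Phi^a|^2+\mu^2|\bar\Phi^a|^2\big)\le C\mathcal D(\omega)+C\int\omega^2|\nabla b|^2+o(1)\int\omega^2 .
\end{equation}
\end{lemma}

\begin{proof}
We use Lemma~\ref{lem:removal} with $G=1$ and divide by $\varrho$. We add Lemma~\ref{lem:cycle}, tested against $\omega\sqrt b$. With \eqref{eq:apriori} this gives
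\[
\frac1{8\varrho}\tr[-\nabla\cdot\omega^2\nabla\gamma]+\Big\langle\frac1\varrho\sum_j\omega_j^2\Phi_j-\int\omega^2b\,\Phi\Big\rangle\le C\mathcal D(\omega)+C\int\omega^2|\nabla b|^2+o(1)\int\omega^2 .
\]
By Lemma~\ref{lem:v}(d),
\[
\Phi_j\ge\Phi^a(x_j)-\frac C{a\varrho}-2a^2,\qquad\Phi\le\Phi^a+y_a*\nu/\varrho .
\]
We also have $\sup_{Q_x}\omega^2\le C\int_{Q_x}\omega^2$ and $\langle\nu(Q_x)\rangle\le C\varrho$. So the expectation on the left is at least
\[
\Big\langle\int\omega^2\Phi^a\,P(1+a^2P)\Phi^a\Big\rangle-Ca^2\int\omega^2 .
\]
For a real function $u$, integration by parts and the Cauchy--Schwarz inequality give
\begin{align*}
\int\omega^2u\,Pu&\ge\tfrac12\int\omega^2(|\nabla u|^2+\mu^2u^2)-2\int|\nabla\omega|^2u^2,\\
\int P(\omega^2u)\,Pu&\ge-C\int\omega^2(|\nabla u|^2+u^2).
\end{align*}
We take $u=\Phi^a$ and multiply the second line by $a^2$. The terms containing $u^2$ with a negative sign are bounded by \eqref{eq:apriori}. Jensen's inequality completes the proof.
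\end{proof}

\section{Stability along a connected set}\label{sec:stability}

Fix a smooth $f\ge0$ supported in the interior of $Q_0$, with $\int f^2=1$. Fix also a smooth $\chi\ge0$ supported in $[-1,1]^3$, with $\int\chi=1$ and $\chi\ge c$ on $Q_0$. For $M\subset\mathbb Z_L^3$ we put
\[
\varrho_M=\sum_{x\in M}f(\cdot-x)^2,\qquad b_M=1+\varrho_M/\varrho .
\]
For a state $\Upsilon$ with one-particle density matrix $\gamma$, the local kinetic energy and the local particle number are
\begin{equation}
\mathcal K_x=\tr[D\cdot1_{Q_x^*}D\,\gamma],\qquad\mathcal N_x=\tr[\chi(\cdot-x)\gamma].
\end{equation}

\begin{proposition}\label{prop:stability}
There are $c_0,\delta_0>0$ such that the following holds. Let $M\subset\mathbb Z_L^3$ be connected with $|M|\ge L$, and let $0<\delta\le\delta_0$. For every $A$ and every state $\Upsilon$ of finite energy,
\begin{equation}\label{eq:stability}
\Tr H_{1,b_M}(A)\Upsilon-TS(\Upsilon)\ge F(0)+\sum_{x\in M}\big(c_0\mathcal K_x+\delta|\mathcal N_x-\varrho|\big)-(C\delta^2+o(1))\varrho|M| .
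\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1. The weight.} Let $2\le R\le L$. For $1\le r\le R$, the $r$-neighborhood of $M$ has volume at most $Cr^2|M|$. To see this, take a maximal $r$-separated subset of $M$. Since $M$ is connected, each of its points has at least $cr$ points of $M$ within distance $r/2$. So the subset has at most $C|M|/r$ elements.

Define
\[
\omega_0=\min\Big\{1,\Big(1-\frac{\ln\dist(\cdot,M)}{\ln R}\Big)_+\Big\}.
\]
Summing over dyadic shells gives $\int|\nabla\omega_0|^2\le C|M|/\ln R$. Let $\omega$ be the convolution of $\omega_0$ with the probability density on $\mathbb R^3$ proportional to $\exp(-\sqrt{1+|x|^2})$. Then $0<\omega\le1$ and $|\nabla\omega|+|\Delta\omega|\le C\omega$. Moreover $\omega\ge c$ on $Q_x^*$ for $x\in M$, and
\begin{equation}\label{eq:capacity}
\mathcal D(\omega)\le\frac{C|M|}{\ln R},\qquad\int\omega^2\le CR^2|M| .
\end{equation}

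\emph{Step 2. Removing the magnetic field.} We put
\[
m=1-\tfrac12\omega^2,\qquad U=\delta\sum_{x\in M}\operatorname{sgn}(\varrho-\mathcal N_x)\,\chi(\cdot-x),\qquad b=1-PU .
\]
For small $\delta_0$, the backgrounds $b$ and $b_M-PU$ take values in $[\frac12,2]$. Completing the square shows that, for any background $b'$,
\begin{equation}\label{eq:square}
H_{m,b'}(A)+\nu(U)-\varrho\int Ub'=H_{m,b'-PU}(A)-\frac\varrho2\int UPU .
\end{equation}
We use this with $b'=b_M$, together with
\[
H_{1,b_M}(A)=H_{m,b_M}(A)+\tfrac12\sum_jD_j\cdot\omega(x_j)^2D_j .
\]
Then we apply \eqref{eq:dia} and \eqref{eq:lipschitz}. Since $\int UPU\le C\delta^2|M|$, the left side of \eqref{eq:stability} is at least
\[
F_{m,b}+\sum_{x\in M}\big(c_0\mathcal K_x+\delta|\mathcal N_x-\varrho|\big)-C(\delta^2\varrho+1)|M| .
\]

\emph{Step 3. Comparison with $F(0)$.} We use the Gibbs state of $H_{m,b}(0)$ as a trial state for $H(0)$. Let $\gamma'$ be its one-particle density matrix and $\bar\Phi$ its mean potential. By \eqref{eq:square} and $\langle\nu\rangle-\varrho b=\varrho P\bar\Phi$,
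\[
F(0)\le F_{m,b}+\tfrac12\tr[-\nabla\cdot\omega^2\nabla\gamma']-\varrho\int UP\bar\Phi+\frac\varrho2\int UPU .
\]
We have $\bar\Phi=(1+a^2P)\bar\Phi^a$, and $\omega\ge c$ on the support of $U$. Hence
\begin{align*}
\Big|\int UP\bar\Phi\Big|&=\Big|\int\big(\nabla U\cdot\nabla\bar\Phi^a+\mu^2U\bar\Phi^a+a^2\bar\Phi^aP^2U\big)\Big|\\
&\le C(\delta^2+a^2)|M|+C\int\omega^2\big(|\nabla\bar\Phi^a|^2+\mu^2|\bar\Phi^a|^2\big).
\end{align*}
Lemma~\ref{lem:energy}, \eqref{eq:capacity} and $\int|\nabla b|^2\le C\delta^2|M|$ now give
\[
F(0)\le F_{m,b}+C\varrho|M|\Big(\delta^2+\frac1{\ln R}+o(1)R^2\Big).
\]
It remains to let $R\to\infty$ sufficiently slowly as $\vartheta\to0$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Local modes and vorticity}

A gauge transformation allows us to assume $\operatorname{div}A_{\mathrm{per}}=0$. Then $\int_\Lambda|\nabla A|^2\le\int_\Lambda|B|^2$. We put
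\[
\bb_x=\|\nabla A\|_{L^2(Q_x^*)},\qquad\tilde A=\eta*A,\qquad\tilde B=\eta*B .
\]
By the Poincar\'e--Sobolev inequality,
\begin{equation}\label{eq:bx}
\|A-\tilde A(x)\|_{L^6(Q_x^*)}+\sup_{x+[-2,2]^3}|\nabla\tilde A|\le C\bb_x,\qquad\sum_x\bb_x^2\le C\int_\Lambda|B|^2 .
\end{equation}
To each lattice site we attach the mode
\[
f_x(y)=f(y-x)\,e^{-i\tilde A(x)\cdot(y-x)} .
\]
These modes are orthonormal, and $\|Df_x\|^2\le C(1+\bb_x^2)$.

Let $z_x\ne0$ be a complex number assigned to $f_x$. We extend $z$ to $\mathbb Z^3$ by the magnetic periodic boundary conditions, which $x\mapsto\langle f_x,\psi\rangle$ obeys for every one-particle function $\psi$. For an oriented edge $e=(x,x')$ let
\[
\theta_e=\arg\big(\bar z_xz_{x'}e^{i\int_e\tilde A}\big)\in[-\pi,\pi],\qquad\theta_{-e}=-\theta_e .
\]
This is a periodic function of $e$. The vorticity of an oriented plaquette $p$ is
\begin{equation}
q_p=\frac1{2\pi}\Big(\sum_{e\in\partial p}\theta_e-\int_p\tilde B\Big)\in\mathbb Z .
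\end{equation}
It depends only on the four corners of $p$. If $x$ is one of them, then $|q_p|\le2+C\bb_x$. Since $\operatorname{div}\tilde B=0$, the function $q$ is closed, meaning that its sum over the boundary of any lattice cube vanishes.

\subsection{Following the vortex lines}

Given $z$, we explore the lattice cubes, that is, the unit cubes with vertices in $\mathbb Z_L^3$. At the start, all cubes that touch the boundary of a box of $\mathcal P_\ell$ are \emph{active}. We read the values $z_x$ at the vertices of active cubes, one at a time and in a fixed order. Whenever an active cube is found to have a face with $q_p\ne0$, the cube on the other side of that face becomes active too. The process stops when all vertices of active cubes have been read.

Let $M$ be the set of sites that have been read, and let $\mathcal V$ be the set of faces of active cubes with $q_p\neq0$. The choice of the next site, and the decision to stop, depend only on values already read. The set $M$ is connected, and
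\begin{equation}\label{eq:M}
L\le|M|\le CL^3/\ell+8|\mathcal V| .
\end{equation}

\begin{lemma}\label{lem:flux}
For every outcome of the exploration,
\[
\sum_{\Omega\in\mathcal P_\ell}\Big|\int_\Omega B\Big|\le C\Big(|\mathcal V|+\int_\Lambda|B|^2+\frac{L^3}\ell\Big).
\]
\end{lemma}

\begin{proof}
Give $z$ arbitrary nonzero values outside $M$. An active cube has all its faces with $q_p\ne0$ in $\mathcal V$, and an inactive cube has no face in $\mathcal V$. So $q1_{\mathcal V}$ is closed, and so is $q-q1_{\mathcal V}$.

The latter function vanishes on the boundary of each box $\Omega$. Its sum over a horizontal cross-section $\Sigma$ of $\Omega$ at integer height is therefore zero. It follows that
\[
\Big|\int_\Sigma\tilde B_3\Big|=\Big|\sum_{e\in\partial\Sigma}\theta_e-2\pi\sum_{p\in\mathcal V,\,p\subset\Sigma}q_p\Big|\le C\ell+2\pi\sum_{p\in\mathcal V,\,p\subset\Sigma}|q_p| .
\]
We sum this over the cross-sections of $\Omega$, omitting the top one.

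The difference between $\sum_\Sigma\int_\Sigma\tilde B_3$ and $\int_\Omega\tilde B_3$ is bounded by the integral of $|\tilde B|$ over the side walls, because $\operatorname{div}\tilde B=0$. The difference between $\int_\Omega\tilde B_3$ and $\int_\Omega B_3$ is bounded by the integral of $|B|$ within distance one of $\partial\Omega$. Both are at most $C\sum_{x\in\partial\Omega}\bb_x$.

We now sum over $\Omega$ and use $\bb_x\le1+\bb_x^2$, the bound on $|q_p|$, and \eqref{eq:bx}. The other two components of $B$ are treated in the same way.
\end{proof}

\subsection{Adaptive c-number substitution}

For one mode $f_x$, factor the Fock space into the space of that mode and the space of its orthogonal complement. Let $|z\rangle$ be the coherent states of the mode, and let $\mathrm dz$ be Lebesgue measure on $\mathbb C$ divided by $\pi$. For a state $\Gamma$ put
\[
\zeta(z)=\Tr\langle z|\Gamma|z\rangle,\qquad\Upsilon^z=|z\rangle\langle z|\otimes\frac{\langle z|\Gamma|z\rangle}{\zeta(z)} .
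\]
Then $\zeta$ is a probability density. The entropy inequality of Deuchert and Seiringer \cite[Lemma~3.2]{DS}, whose proof uses only this factorization, states that
\begin{equation}\label{eq:DS}
S(\Gamma)\le\int S(\Upsilon^z)\zeta(z)\de z-\int\zeta(z)\ln\zeta(z)\de z .
\end{equation}
By comparison with the density $\varrho^{-1}e^{-|z|^2/\varrho}$, the last term is at most $\int(|z|^2/\varrho+\ln\varrho)\zeta(z)\de z$.

\begin{lemma}\label{lem:substitution}
There is a random outcome $(M,(z_x)_{x\in M})$ of the exploration, together with a random state $\Upsilon$, such that the following holds. In $\Upsilon$ each mode $f_x$ with $x\in M$ is in the coherent state $|z_x\rangle$, and
\begin{equation}\label{eq:substitution}
F(A)\ge\mathbb E\Big[\Tr H_{1,b_M}(A)\Upsilon-TS(\Upsilon)-C\sum_{x\in M}\Big(\bb_x^2+(1+T)\Big(\frac{\mathcal N_x}\varrho+\ln\varrho\Big)\Big)\Big].
\end{equation}
\end{lemma}

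\begin{proof}
Let $\mathbb H$ be a normal ordered polynomial in creation and annihilation operators. Let $\mathbb H^x$ be the result of applying $\exp(-\partial\bar\partial)$ to it in the variables $a(f_x),a^*(f_x)$. The lower symbol of $\mathbb H^x$ in this mode is the upper symbol of $\mathbb H$, see \cite{LSY}. Hence $\Tr\mathbb H\Gamma=\int\Tr[\mathbb H^x\Upsilon^z]\zeta(z)\de z$. With \eqref{eq:DS} we obtain
\[
\Tr\mathbb H\Gamma-TS(\Gamma)\ge\int\Big(\Tr\mathbb H^x\Upsilon^z-TS(\Upsilon^z)-T\big(|z|^2/\varrho+\ln\varrho\big)\Big)\zeta(z)\de z .
\]

The integrand contains a functional of the same form as the left side. We start with $H(A)$ and its Gibbs state. At each step we apply the inequality to the current operator and the current state, at the site that the exploration selects from the earlier values. These values are almost surely nonzero. After at most $L^3$ steps we have
\[
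F(A)\ge\mathbb E\Big[\Tr H^M\Upsilon-TS(\Upsilon)-T\sum_{x\in M}\big(|z_x|^2/\varrho+\ln\varrho\big)\Big].
\]
Here $H^M$ arises from $H(A)$ by summing over all Wick contractions with $-\Pi$, where $\Pi=\sum_{x\in M}|f_x\rangle\langle f_x|$.

Since $\Pi(y,y)=\varrho_M(y)$, the direct contractions change the background density from $\varrho$ to $\varrho+\varrho_M$. Thus
\[
H^M=H_{1,b_M}(A)-\tr[\Pi D^2]-\frac1\varrho\iint v(y-y')\Pi(y,y')a_y^*a_{y'}+\frac1{2\varrho}\iint v(y-y')|\Pi(y,y')|^2 .
\]
The last term is nonnegative. The operator with kernel $v(y-y')f_x(y)\overline{f_x(y')}$ is bounded by $C1_{Q_x}$, and $1_{Q_x}\le C\chi(\cdot-x)$. Finally, $|z_x|^2\le C\mathcal N_x$ and $\|Df_x\|^2\le C(1+\bb_x^2)$. This proves \eqref{eq:substitution}.
\end{proof}

\subsection{The energy of a vortex}

\begin{lemma}\label{lem:vortex}
There are $\epsilon_0,C_2>0$ with the following property. If $x$ is a corner of a plaquette $p\in\mathcal V$ and $\bb_x\le\epsilon_0$, then $\mathcal N_x\le C_2\mathcal K_x$ in the state $\Upsilon$.
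\end{lemma}

\begin{proof}
In this proof all norms are taken over $Q_x^*$. For a one-particle function $\psi$, put
\[
\psi^x(y)=e^{i\tilde A(x)\cdot(y-x)}\psi(y),\qquad c_\psi=\frac{\langle f_x,\psi\rangle}{\int f}.
\]
The number $c_\psi$ is a weighted mean of $\psi^x$. By \eqref{eq:bx} and the inequalities of Poincar\'e, H\"older and Sobolev,
\[
\|\psi^x-c_\psi\|_{H^1}\le C\|\nabla\psi^x\|_2\le C\|D\psi\|_2+C\bb_x\|\psi^x\|_{H^1}.
\]
For small $\epsilon_0$ this gives $\|\psi^x-c_\psi\|_{H^1}\le C\|D\psi\|_2+C\bb_x|c_\psi|$.

Let $x'$ be a corner of $p$. Since $|\tilde A(x')-\tilde A(x)|\le C\bb_x$, we obtain
\begin{align*}
\|\psi\|_2^2&\le C|\langle f_x,\psi\rangle|^2+C\|D\psi\|_2^2,\\
\big|e^{i\tilde A(x)\cdot(x'-x)}\langle f_{x'},\psi\rangle-\langle f_x,\psi\rangle\big|^2&\le C\|D\psi\|_2^2+C\bb_x^2|\langle f_x,\psi\rangle|^2 .
\end{align*}
These are inequalities between quadratic forms, and we take their trace with the one-particle density matrix of $\Upsilon$. The modes at the corners of $p$ are in coherent states. With $w_{x'}=e^{i\tilde A(x)\cdot(x'-x)}z_{x'}$ we therefore get
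\begin{equation}\label{eq:corners}
\mathcal N_x\le C|z_x|^2+C\mathcal K_x,\qquad|w_{x'}-z_x|^2\le C\mathcal K_x+C\bb_x^2|z_x|^2 .
\end{equation}

Suppose that $|w_{x'}-z_x|<|z_x|/10$ for all four corners. Then the arguments of the $w_{x'}$ differ by less than $1/4$, so $|\theta_e|\le\frac14+C\bb_x$ on each edge of $p$. It follows that $2\pi|q_p|\le1+C\bb_x<2\pi$, which contradicts $p\in\mathcal V$.

Hence $|w_{x'}-z_x|\ge|z_x|/10$ for some corner. For small $\epsilon_0$, the second bound in \eqref{eq:corners} gives $|z_x|^2\le C\mathcal K_x$. The first bound then gives the claim.
\end{proof}

\subsection{The final bound}

\begin{proof}[Proof of Theorem~\ref{thm:flux}]
Let $\delta\le\min\{\delta_0,2c_0/C_2\}$ and $I=\int_\Lambda|B|^2$. We apply Proposition~\ref{prop:stability} to each outcome in \eqref{eq:substitution}. We have $\mathcal N_x\le\varrho+|\mathcal N_x-\varrho|$ and $(1+T)\ln\varrho=o(1)\varrho$. So, for $\vartheta$ small depending on $\delta$,
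\[
F(A)-F(0)\ge\mathbb E\Big[\sum_{x\in M}\Big(c_0\mathcal K_x+\frac\delta2|\mathcal N_x-\varrho|\Big)-(C\delta^2+o(1))\varrho|M|\Big]-CI .
\]

Let $\mathcal S\subset M$ be the set of corners $x$ of plaquettes in $\mathcal V$ for which $\bb_x\le\epsilon_0$. For $x\in\mathcal S$, Lemma~\ref{lem:vortex} gives
\[
c_0\mathcal K_x+\frac\delta2|\mathcal N_x-\varrho|\ge\frac\delta2\big(\mathcal N_x+|\mathcal N_x-\varrho|\big)\ge\frac\delta2\varrho .
\]
By \eqref{eq:bx}, at most $CI$ sites have $\bb_x>\epsilon_0$. Hence $|\mathcal V|\le C|\mathcal S|+CI$. Put
\[
\mathcal Y=|\mathcal S|+I+L^3/\ell .
\]
By \eqref{eq:M} and Lemma~\ref{lem:flux}, both $|M|$ and $\sum_\Omega|\int_\Omega B|$ are at most $C\mathcal Y$. Therefore
\[
F(A)-F(0)\ge\Big(\frac\delta2-C\delta^2-o(1)\Big)\varrho\,\mathbb E\mathcal Y-\frac\delta2\varrho\Big(I+\frac{L^3}\ell\Big).
\]
We choose $\delta_*$ small and then $\vartheta(\delta)$ small, so that the first bracket is at least $\delta/4$. This proves \eqref{eq:main}.
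\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:meissner}]
By definition,
\[
\mathcal G(A)-\mathcal G(0)=F(A)-F(0)+\kappa^2\varrho\int|B|^2-2\kappa^2\varrho\int\Bex\cdot B .
\]
Since $\|\Bex^\ell\|_\infty\le B_*$, we have
\[
2\kappa^2\int\Bex\cdot B\le c_*\delta\sum_{\Omega\in\mathcal P_\ell}\Big|\int_\Omega B\Big|+\frac{\kappa^2}4\int|B|^2+4\kappa^2\int|\Bex-\Bex^\ell|^2 .
\]
Together with \eqref{eq:main} and $\delta\le\kappa^2/4$, this gives \eqref{eq:meissner}.

For (a) we take $\ell=L$. For (b) we take $\ell=\lfloor\sqrt L\rfloor$. Then $L^{-3}\int|\Bex-\Bex^\ell|^2\to0$, as one sees by approximating $B_0$ in $L^2$ by continuous functions. Since $\inf\mathcal G\le\mathcal G(0)$, the claim follows.
\end{proof}

\appendix

\section{Some properties of the pair potential}

\begin{lemma}\label{lem:v}
For large $L$ and $L^{-3/2}\le\mu\le1$ the following statements hold.
\begin{enumerate}
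\item[(a)] We have $\inf v>0$ and $v(x)\le C(1+|x|^{-1})$.
\item[(b)] We have $\sum_x\sup_{Q_x}|\nabla v*\eta|^2\le C$.
\item[(c)] Let $k$ be a radial probability density supported in $\cB_r(0)$, with $r\le3$. There is $c_k\in[c,1]$ such that $0\le v-c_k\,k*v\le v1_{\cB_r(0)}$.
\item[(d)] For $0<a\le1$, let $y_a$ be the kernel of $(P+a^{-2})^{-1}$ and $v_a=v-y_a$. Then $y_a\ge0$, $\int y_a\le a^2$ and $|v_a|\le C/a$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $v$ is the periodization of $Y(x)=e^{-\mu|x|}/(4\pi|x|)$. The periodic images contribute at most $C(\mu^2L^3)^{-1}+C/L\le C$. This gives (a).

By Sobolev's inequality, the sum in (b) is at most $C\|\nabla v*\eta\|_{H^2}^2$. This is bounded by
\[
CL^{-3}\sum_{p\ne0}(1+p^2)^2\,p^{-2}\,|\hat\eta(p)|^2\le C ,
\]
where $p$ runs over $(2\pi/L)\mathbb Z^3$.

For (c), consider the average of $Y$ over the sphere of radius $s$ about $x$. It equals $Y(x)\sinh(\mu s)/(\mu s)$ if $|x|\ge s$, and it is smaller than this if $|x|<s$. So the claim holds with
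\[
c_k^{-1}=\int k(y)\,\frac{\sinh(\mu|y|)}{\mu|y|}\de y .
\]

In (d), $y_a$ is a periodized Yukawa potential with integral $(\mu^2+a^{-2})^{-1}$. The Fourier multiplier of $v_a$ is $(p^2+\mu^2)^{-1}(1+a^2(p^2+\mu^2))^{-1}$. Its sum over $p$ is at most $CL^3/a$.
\end{proof}

\end{document}
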